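\documentclass{article}
\usepackage{amsmath,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\epf}{$\hfill\Box$\bigskip}
\begin{document}

\title{\large\textbf{KPZ EXPONENTS IN A CONTINUUM GROWTH MODEL}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent An infection spreads in the plane at unit speed, and each disc of a Poisson collection is invaded instantly when it is touched. The model is rotation invariant, so its asymptotic shape is a disc. For a class of radius distributions with all moments finite, and for every small enough intensity, we prove that the fluctuations have the exponents predicted by Kardar, Parisi and Zhang. The passage time over distance $n$ has variance $n^{2/3+o(1)}$, the expected deviation of geodesics from a straight line is $n^{2/3+o(1)}$, and the expected error in the shape theorem at time $t$ is $t^{1/3+o(1)}$. The proof uses no exact solution and no unproved hypothesis.
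\end{abstract}

\section{Introduction}

The asymptotic shape of a lattice growth model such as that of Richardson (1973) cannot be computed. Deijfen (2003) built a growth model from Poisson distributed balls instead, and rotation invariance then identifies the shape as a Euclidean ball. The next question is how far the infected region is from this ball. In the plane, the prediction of Kardar, Parisi and Zhang (1986) is that the passage time over distance $n$ fluctuates by $n^{1/3}$ and that the optimal path wanders by $n^{2/3}$.

These exponents have been proved for exactly solvable directed models; see Baik, Deift and Johansson (1999), Johansson (2000), Cator and Groeneboom (2006) and Bal\'azs, Cator and Sepp\"al\"ainen (2006). For undirected first-passage models the known bounds are far apart. On the lattice, the variance was bounded by $Cn$ in Kesten (1993) and by $Cn/\log n$ in Benjamini, Kalai and Schramm (2003). For rotation invariant models, Basu, Sidoravicius and Sly (2026) and Armstrong and Bou-Rabee (2026) reached $n^{1-\varepsilon}$ for some $\varepsilon>0$. From below, Newman and Piza (1995) obtained the variance exponent $1/4$ in directions of curvature. A relation between the two exponents was proved conditionally by Chatterjee (2013), and for planar rotation invariant models by Basu, Sidoravicius and Sly (2023).

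We determine both exponents in the following relative of Deijfen's model. It grew out of the analysis of her model by Gou\'er\'e and Marchand (2008) and was studied by Gou\'er\'e and Th\'eret (2017). Discs are centered at the points of a Poisson process with intensity $\lambda$ in $\mathbb{R}^2$, and their radii are i.i.d.\ with density $f$. The infection travels at unit speed outside the discs and at infinite speed inside them. Let $T(y,y')$ be the resulting passage time, and let $S_t=\{y;\ T(0,y)\leq t\}$. By subadditivity, $T(0,ne_1)/n$ converges to a constant $\mu$. We assume that the radii are at least 1 and that, for some $\beta\in(1,2)$ and $0<c_f\leq C_f<\infty$,
\begin{equation}\label{eq:f}
c_f\exp(-\log^\beta r)\leq f(r)\leq C_f\exp(-\log^\beta r),\qquad r\geq 1.
\end{equation}
In particular, the radii have all moments. Let $D_n$ be the largest distance from the segment $[0,ne_1]$ to a point on a geodesic between its endpoints (geodesics are defined in Section 2).

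\begin{theorem}[KPZ exponents]\label{th:main}
Assume (\ref{eq:f}). There is a $\lambda_0>0$ such that, for each fixed $\lambda\in(0,\lambda_0)$,
$$
\Var\,T(0,ne_1)=n^{2/3+o(1)}\quad\textrm{and}\quad \E[D_n]=n^{2/3+o(1)}\quad\textrm{as }n\to\infty.
$$
\end{theorem}

This also gives the order of the error in the shape theorem. Let $H_t$ be the infimum of all $h\geq0$ such that $B(0,t/\mu-h)\subset S_t\subset B(0,t/\mu+h)$.

\begin{theorem}\label{th:shape}
Under the same assumptions, $\E[H_t]=t^{1/3+o(1)}$. For each $\varepsilon>0$, almost surely $H_t\leq t^{1/3+\varepsilon}$ for all large $t$.
\end{theorem}

As in the solvable models, the heart of the matter is that moving the target sideways by $x$ changes the passage time by about $\sqrt{x}$. There, this comes from an explicit stationary measure. Here we rotate the target about the origin and integrate by parts in the Poisson process. The derivative of the mean square increment is then carried by a single disc, where the two geodesics separate. This gives the upper bounds. Integration by parts was used for the KPZ equation by Gu and Quastel (2024); see also Gu, Quastel and Xian (2026) on covariances and coalescence in the directed landscape.

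For the lower bounds we must show that the derivative is positive. Planarity gives the right sign as long as the geodesics head towards their targets, but an undirected geodesic may turn backwards where it separates from its neighbor. Such a turn requires two large discs or something still less likely. We show that its contribution is outweighed by configurations in which one larger disc covers the whole turn. This comparison is the reason for (\ref{eq:f}). We do not prove the theorems for bounded radii, or for Deijfen's original dynamics, in which two paths can cross without meeting.

Section 2 sets up the model and Section 3 collects some estimates. Section 4 contains the rotation identity and the upper bounds. The geometric part of the lower bound is in Section 5 and the probabilistic part in Section 6. The theorems are proved in Section 7.

\section{Description of the model}

Discs are closed and are written $A=B(z_A,r_A)$. A point counts as a disc of radius zero. Let $\omega$ be the Poisson process of discs, with intensity $\lambda\,dz\,f(r)dr$, and let $\omega^\rho$ consist of its discs of radius at most $\rho$. By (\ref{eq:f}),
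$$
\bar F(t):=\int_t^\infty f(r)\,dr\leq Ct\exp(-\log^\beta t),\qquad t\geq1.
$$
Throughout, $\lambda$ is small. Constants $c,C$ do not depend on $\lambda$, while those hidden in $O(\cdot)$ and $o(\cdot)$ may. An event holds \emph{with overwhelming probability} (w.o.p.) in $n$ if its complement has probability $O(n^{-k})$ for every $k$. For example, w.o.p.\ all discs meeting $B(0,n)$ have radius at most $n^\varepsilon$.

For a configuration $\eta$ of discs, let $T^\eta(A,A')$ be the infimum, over polygonal paths from $A$ to $A'$, of the length spent outside the discs of $\eta$. Thus $T=T^\omega$. Passage times are 1-Lipschitz in $z_A$ and in $r_A$. Altering the discs contained in a fixed disc of radius $R$ changes each passage time by at most $2R$. If a disc $A$ is added, then
\begin{equation}\label{eq:add}
T^{\eta+A}(y,y')=\min\{T^\eta(y,y'),\ T^\eta(y,A)+T^\eta(A,y')\}.
\end{equation}

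A \emph{chain} from $A$ to $A'$ is a sequence $A=A_0,A_1,\ldots,A_{k+1}=A'$, where $A_1,\ldots,A_k$ are distinct discs of the configuration. Its \emph{trace} is the polygonal line through the centers. The part of the $j$th segment outside $A_j\cup A_{j+1}$ is a \emph{gap}, of length $\dist(A_j,A_{j+1})$, and the \emph{cost} of the chain is the total length of its gaps. The passage time is the infimum of the costs: a path yields a chain if we list the first disc it meets, the first other disc it meets from its last visit to that one onwards, and so on.

A \emph{geodesic} is a chain of minimal cost which, among such chains, has the fewest discs. Its subchains are geodesics, and two of its discs that are not consecutive are disjoint. If its two ends are points or discs of the configuration, then the passage time between two points on the trace is the total length of the gaps between them. If it runs from an arbitrary disc $A$ to a point $v$, then its trace, apart from an initial piece inside $A$, is a minimizing path from $A$ to $v$. In particular,
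\begin{equation}\label{eq:split}
T(A,v)=T(A,y)+T(y,v)\quad\textrm{for every $y\notin A$ on the trace.}
\end{equation}

The following path count is in the spirit of Gou\'er\'e and Marchand (2008).

\begin{lemma}\label{lem:linear}
Let $\rho\geq2$ and $L\geq4\rho$. Outside an event of probability at most $C\rho\exp(-cL/(\rho\log^2\rho))$, every chain in $\omega^\rho$ from the origin to a point, with a trace of length at least $L$, costs at least $L/2$. The same statement holds for $\omega$ w.o.p.\ in $L$.
\end{lemma}

\pf Let $p_j$ be the probability that a radius is in $[2^j,2^{j+1})$, and put $k_j=\lceil L/(32\cdot2^j(j+1)^2)\rceil$. The expected number of sequences of $k_j$ such discs whose centers can be visited in order by a path of length $L$ from the origin is $(2\pi\lambda p_jL^2)^{k_j}/(2k_j)!$. This is at most $e^{-k_j}$ for small $\lambda$, since $p_j4^j(j+1)^4$ is bounded. Suppose that no such sequence exists for any $j$ with $2^j\leq\rho$. The discs whose centers are visited in the first $L$ units of a trace then have total diameter at most $\sum_j2^{j+2}(k_j-1)\leq L/4$, and the next disc covers at most $\rho$ of these units. Hence the gaps have length at least $L/2$. For $\omega$, take $\rho=\sqrt L$ and note that w.o.p.\ no larger disc meets $B(0,L)$. \epf

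It follows that the time constants of $\omega$ and $\omega^\rho$ are in $[1/2,1]$. Also, almost surely only finitely many discs can be reached at a given cost, so geodesics exist between all pairs of discs. On the event of the lemma, a geodesic from $0$ to a point $y$ with $|y|<L/2$ has a trace shorter than $L$.

\section{Preliminaries}

We begin with a standard consequence of rotation invariance; compare Howard and Newman (2001).

\begin{lemma}\label{lem:double}
Let $T$ and $\mu$ refer to either $\omega$ or $\omega^\rho$. Let $\tau$ be a deterministic function, $\alpha>0$ and $\gamma\in(0,1)$. Suppose that for each $L\geq L_0$, with probability at least $1/2$,
$$
|T(y,y')-\tau(|y-y'|)|\leq\alpha L^\gamma\quad\textrm{for all }y,y'\in B(0,L).
$$
Then $|\tau(s)-\mu s|\leq C_\gamma\alpha L^\gamma$ whenever $L\geq L_0$ and $s\leq2L$.
\end{lemma}

\pf The time $T(-se_1,se_1)$ is at most $T(-se_1,0)+T(0,se_1)$. It is at least the sum of the times needed to reach distance $s$ from $-se_1$ and from $se_1$. Hence $|\tau(2s)-2\tau(s)|\leq3\alpha\max(2s,L_0)^\gamma$. Apply this to $2^js$, divide by $2^{j+1}$ and sum over $j\geq0$, using that $\tau(s)/s\to\mu$. \epf

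Next we measure how close the metric is to a Euclidean one locally. The letter $N$ always denotes one of $1,2,4,\ldots$, and $\Lambda_N(z)$ is the dyadic square of side $N$ containing $z$. For such a square $\Lambda$, with center $z_\Lambda$, let $\omega_\Lambda$ consist of the discs of $\omega$ centered in $B(z_\Lambda,50N)$. The \emph{defect} of a configuration $\eta$ is
$$
d_\Lambda(\eta)=\min_{1/2\leq\mu'\leq1}\ \max_{y,y'\in B(z_\Lambda,6N)}\big|T^\eta(y,y')-\mu'|y-y'|\big|.
$$
Since travel inside a disc is free,
\begin{equation}\label{eq:rad}
\min(r_A,N)\leq2d_\Lambda(\eta)\quad\textrm{for each $A\in\eta$ centered in }B(z_\Lambda,3N).
\end{equation}
Put $d_0(\Lambda)=d_\Lambda(\omega_\Lambda)$, and let $d_1(\Lambda)$ be the least defect obtainable by deleting at most one disc from $\omega_\Lambda$. Both vanish if $\omega_\Lambda$ is empty. If the deleted disc has radius $r$, then $d_1\leq d_0\leq d_1+2r$.

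\begin{lemma}\label{lem:defect}
If $\Lambda$ has side $N$ and $t\geq2N^{0.97}$, then
\begin{eqnarray*}
P(d_1(\Lambda)>N^{0.97})&\leq& C\exp(-\tfrac32\log^\beta N),\\
P(d_0(\Lambda)>t)&\leq& C\exp(-\tfrac32\log^\beta N)+CN^2\bar F(t/4).
\end{eqnarray*}
\end{lemma}

\pf We use the following case of the convex distance inequality of Talagrand (1995). Let $\mathcal{E},\mathcal{E}'$ be events in a product space. Suppose that each point of $\mathcal{E}$ has a set of at most $J$ coordinates, in at least $k$ of which it differs from any given point of $\mathcal{E}'$. Then $P(\mathcal{E})P(\mathcal{E}')\leq\exp(-k^2/4J)$.

Let $N$ be large, $\rho=N^{0.9}$ and $L\geq N$. We work in $\omega^\rho$, and take as coordinates its restrictions to squares of side $\rho$. Fix $y,y'\in B(0,2L)$. By Lemma \ref{lem:linear}, a geodesic between them has a trace shorter than $10L$, except with probability $C\exp(-L^{0.05})$. Such a trace meets at most $CL/\rho$ squares. In a configuration that differs in only $k$ of these squares, the passage time is larger by at most $Ck\rho$. Hence
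$$
P(T^{\omega^\rho}(y,y')\leq s\textrm{ with such a trace})\,P(T^{\omega^\rho}(y,y')\geq s+u)\leq\exp(-cu^2/L\rho).
$$
Take $u=\rho^{1/2}L^{0.51}$, and let $s$ or $s+u$ be the median. A union bound over pairs of lattice points shows that all passage times in $B(0,L)$ are within $Cu$ of their medians, except with probability $C\exp(-L^{0.01})$. By Lemma \ref{lem:double}, the medians can be replaced by a linear function of the distance.

By Lemma \ref{lem:linear} again, geodesics between lattice points of $B(z_\Lambda,7N)$ stay in $B(z_\Lambda,50N)$, apart from an event of similar probability. Thus $d_\Lambda(\omega_\Lambda\cap\omega^\rho)\leq CN^{0.96}$, except with probability $C\exp(-N^{0.01})$. The probability that $\omega_\Lambda$ has two discs of radius above $\rho$ is at most $(CN^2\bar F(\rho))^2$, and $2\cdot0.9^\beta>3/2$. This gives the first bound. If $d_0>t$ and $d_1\leq t/2$, the deleted disc has radius above $t/4$, which gives the second. \epf

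A small defect makes geodesics nearly straight. It will be important that the discs at the two ends of a stretch may have any size.

\begin{lemma}\label{lem:ellipse}
Let $\Lambda$ have side $N$ and let $z\in B(z_\Lambda,2N)$. Consider a geodesic in a configuration $\omega'$, whose ends are points or discs of $\omega'$, and a stretch of its trace from $p$ to $q$ inside $B(z,N)$. Suppose that the discs whose centers are vertices strictly between $p$ and $q$ belong to some $\eta\subset\omega'$ with $d:=d_\Lambda(\eta)<N/2$. Then each point $y$ of the stretch satisfies
$$
|p-y|+|y-q|\leq|p-q|+Cd.
$$
In particular, the stretch is within $C\sqrt{Nd}$ of the segment $[p,q]$.
\end{lemma}

\pf Let $A_1,\ldots,A_k$ be these discs; if $k=0$ there is nothing to prove. Their radii are at most $2d$, by (\ref{eq:rad}). Let $A_0$ and $A_{k+1}$ be the discs before and after them. Let $B_p=B(p,r_p)$ be the largest disc around $p$ contained in $A_0$, with $r_p=0$ if $p\notin A_0$. Define $B_q$ in the same way from $A_{k+1}$. We claim that
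\begin{equation}\label{eq:overlap}
r_p+r_q\leq|p-q|+2d.
\end{equation}
If both radii are positive, this holds because $A_0$ and $A_{k+1}$ are disjoint. If, say, $r_q=0$ and (\ref{eq:overlap}) fails, then $A_0$ contains $B(q,2d)$. Then $\dist(A_0,A_{k+1})\leq\dist(A_k,A_{k+1})$, so $A_1,\ldots,A_k$ could be removed from the geodesic, a contradiction.

By (\ref{eq:overlap}), $B_p$ and $B_q$ lie in $B(z_\Lambda,6N)$. The chain $B_p,A_1,\ldots,A_k,B_q$ costs $T^{\omega'}(p,q)$, which is at most $T^\eta(B_p,B_q)$. Splitting it at $A_j$ and using the definition of the defect, we get
$$
\dist(B_p,A_j)+\dist(A_j,B_q)\leq\dist(B_p,B_q)+6d.
$$
With (\ref{eq:overlap}), this gives the inequality at the center of $A_j$. It extends to the whole stretch by convexity. \epf

The last lemma is the straightness argument of Newman (1995).

\begin{lemma}\label{lem:newman}
Let $\gamma\in(0,1/2]$ and $L_0\geq1$. Suppose that $|T(y,y')-\mu|y-y'||\leq L^\gamma$ for all $L\geq L_0$ and $y,y'\in B(v,L)$. Take a minimizing path from $y\in B(v,L_0)$ to a point $a$. For $L_0\leq L\leq|a-y|$, let $p(L)$ be its first point at distance $L$ from $y$. Then the angle between $p(L)-y$ and $a-y$ is at most $CL^{(\gamma-1)/2}$.
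\end{lemma}

\pf Let $q=p(2L)$, or $q=a$ if $2L>|a-y|$. Additivity of $T$ along the path gives $L+|p(L)-q|\leq|y-q|+CL^\gamma$. So the angle between $p(L)-y$ and $q-y$ is at most $CL^{(\gamma-1)/2}$. Now sum over $L,2L,4L,\ldots$ \epf

\section{Rotating the target}

Let $b_\varphi=n(\cos\varphi,\sin\varphi)$, and write $b=b_0$ and $b'=b_\varphi$. We study the increment
$$
Y=Y_\varphi=T(0,b')-T(0,b).
$$
For a disc $A$ and a point $v$, define
$$
g_v(A)=T(0,v)-T(0,A)-T(A,v).
$$
By (\ref{eq:add}), adding $A$ lowers $T(0,v)$ by the positive part $g_v(A)_+$. Put
$$
m(A)=\min\{g_b(A),g_{b'}(A)\}_+,\qquad \Delta(A)=g_{b'}(A)-g_b(A)=Y+T(A,b)-T(A,b').
$$
These functions are 2-Lipschitz in $z_A$, and $m(A)\leq2r_A$. We also write $m(z,r)$ and $\Delta(z,r)$ when $A=B(z,r)$. Let $z^t$ be the point reached from $z$ by moving an arc length $t$ counterclockwise on the circle around the origin, and let $\partial$ be the derivative along this motion (taken as zero where it does not exist). Finally, let
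$$
d\nu=\lambda|z|\,dz\,f(r)dr.
$$
We will use the Mecke formula (Last and Penrose (2018), Theorem 4.1). It states that
$$
\E\sum_{A\in\omega}h(A,\omega-A)=\lambda\int\E[h(B(z,r),\omega)]\,dz\,f(r)dr
$$
for nonnegative or integrable $h$. Call $A\in\omega$ \emph{pivotal} if it belongs to every minimizing chain from $0$ to $b$ and to every one from $0$ to $b'$. Let $Z_\varphi$ be the maximum of $r_A|z_A|$ over the pivotal discs, or zero if there are none. By Lemma \ref{lem:linear}, $\|Z_\varphi\|_k=O(n^{1+\varepsilon})$ for all $k$ and $\varepsilon>0$, uniformly in $\varphi$.

\begin{lemma}\label{lem:one}
For every nonnegative function $\Phi$ of the configuration,
$$
\E\int\Phi(\omega+A)\,m(A)\,|\partial\Delta(A)|\,d\nu\leq4\E[\Phi Z_\varphi].
$$
\end{lemma}

\pf By the Mecke formula, the left side is the expectation of $\Phi(\omega)$ times $\sum_{A\in\omega}|z_A|\,m(A)|\partial\Delta(A)|$, with $m$ and $\Delta$ computed in $\omega-A$. Only pivotal discs contribute, each at most $4r_A|z_A|$. We show that at most one does.

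Suppose that $A$ and $A'$ are pivotal and that $A$ comes first on some minimizing chain to $b$. There is then a minimizing chain from $0$ to $A$ that avoids $A'$. Since $A'$ is pivotal, every minimizing chain from $A$ to $v$ must contain $A'$, for both $v=b$ and $v=b'$. Thus deleting $A'$ from $\omega-A$ strictly increases $T(A,v)$, and this remains true when $A$ is moved slightly to $\tilde A$. So $T(\tilde A,v)=T(\tilde A,A')+T(A',v)$ in $\omega-A$ for both targets, and $\Delta$ is constant near $A$. \epf

\begin{prop}[Rotation identity]\label{prop:id}
For every polynomial $\Psi$,
$$
\frac{d}{d\varphi}\E[\Psi(Y_\varphi)]=\E\int\Psi''(Y-\Delta)\,m\,\partial\Delta\,d\nu.
$$
\end{prop}

\pf Rotating $b'$ has the same effect on $T(0,b')$ as rotating all discs in the opposite direction. Only finitely many discs matter, and $T(0,b')$ is a Lipschitz function of their centers, so it is almost surely differentiable in them. Hence
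$$
\frac{d}{d\varphi}Y_\varphi=-\sum_{A\in\omega}|z_A|\,\partial_AT(0,b'),
$$
where $\partial_A$ moves $A$ alone. A nonzero term requires $A$ to be on every geodesic to $b'$, so the sum of the absolute values is integrable by Lemma \ref{lem:linear}. Also, $Y_\varphi$ is bounded and $n$-Lipschitz in $\varphi$. Put $G=(g_{b'})_+-(g_b)_+$. Adding $A$ changes $Y$ to $Y-G(A)$, and the Mecke formula gives
$$
\frac{d}{d\varphi}\E[\Psi(Y_\varphi)]=\E\int\Psi'(Y-G)\,\partial(g_{b'})_+\,d\nu.
$$
Now $(g_{b'})_+=m+G_+$. Fix $\omega$ and $r$ and integrate over one circle around the origin. The term $\Psi'(Y-G)\,\partial G_+$ is the derivative of a function of $G$, so its integral vanishes. Integration by parts turns $\Psi'(Y-G)\,\partial m$ into $\Psi''(Y-G)\,m\,\partial G$. Finally, $G=\Delta$ on the open set where $m>0$. The resulting integral converges absolutely by Lemma \ref{lem:one}. \epf

Combining the last two results, we get
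\begin{equation}\label{eq:deriv}
\Big|\frac{d}{d\varphi}\E[\Psi(Y_\varphi)]\Big|\leq4\E\big[|\Psi''(Y_\varphi)|\,Z_\varphi\big].
\end{equation}
Take $\Psi(y)=y^{2k}$. By H\"older's inequality, the right side is at most $16k^2\|Y_\varphi\|_{2k}^{2k-2}\|Z_\varphi\|_k$. Since $Y_0=0$, integration yields
\begin{equation}\label{eq:holder}
\|Y_\varphi\|_{2k}=O\big(n^\varepsilon\sqrt{n\varphi}\big)\quad\textrm{for all $k$ and }\varepsilon>0.
\end{equation}

\begin{prop}\label{prop:upper}
For each $\varepsilon>0$, w.o.p.\ in $n$ we have $D_n\leq n^{2/3+\varepsilon}$ and
$$
\big|T(y,y')-\mu|y-y'|\big|\leq n^{1/3+\varepsilon}\quad\textrm{for all }y,y'\in B(0,n).
$$
\end{prop}

\pf Suppose that the second assertion holds, for all $\varepsilon$, with some $\chi\in[1/3,1]$ in place of $1/3$. This is trivial for $\chi=1$. Then w.o.p.\ each point $y$ on the trace of a geodesic from $0$ to $b$ satisfies $|y|<3n$ and $|y|+|y-b|\leq n+Cn^{\chi+\varepsilon}$. Hence w.o.p.
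$$
D_n\leq W:=\min\{n^{(1+\chi)/2+\varepsilon},4n\}.
$$
Choose $\varphi\leq\pi/2$ with $n\sin\varphi=W/4$. Rotate $[0,b]$ by $\varphi$ about $0$, and then back by $\varphi$ about its other endpoint. The result is a parallel segment, shifted sideways by $W/4$. After nine such moves the shift exceeds $2W$. The passage times along the first and last segments then agree w.o.p.\ with two independent and identically distributed variables, obtained by using only the discs centered within $W$ of each segment. (Parallel copies were used in this way by Chatterjee (2013).) Therefore
\begin{equation}\label{eq:copies}
\|T(0,b)-\E[T(0,b)]\|_{2k}\leq18\|Y_\varphi\|_{2k}+O(1).
\end{equation}
By (\ref{eq:holder}), this is $O(n^{(1+\chi)/4+2\varepsilon})$ for every $k$. Markov's inequality, a union bound over pairs of lattice points and Lemma \ref{lem:double} show that the second assertion holds with $(1+\chi)/4$ in place of $\chi$. The iterates of this map converge to $1/3$, and both assertions follow. \epf

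\section{Ordering of geodesics}

In this section and the next, $x$ is large and
$$
n=\exp(5\log^\beta x),\qquad x/n\leq\varphi\leq2x/n.
$$
Thus $b'$ lies almost vertically above $b$, at a distance of order $x$. All estimates are uniform in $\varphi$. Put
$$
\ell(z)=x+\min\{|z|,|z-b|\}.
$$
Let $\Omega$ be the event that $|T(y,y')-\mu|y-y'||\leq L^{1/2}$ whenever $L\geq x$ and the points $y,y'$ both lie in $B(0,L)$ or both lie in $B(b,L)$. By Proposition \ref{prop:upper}, $\Omega$ holds w.o.p.\ in $x$. The present section is deterministic, and \emph{we assume throughout it that $\Omega$ occurs}.

\begin{lemma}\label{lem:static}
For all points $a,y,z$, and for $v\in\{b,b'\}$,
\begin{eqnarray}
\big|T(a,y)-T(a,z)-\mu(|a-y|-|a-z|)\big|&\leq& C(|y-z|+\ell(z))^{2/3},\label{eq:bus}\\
\big|g_v(z)+\mu(|z|+|z-v|-n)\big|&\leq& C\ell(z)^{2/3}.\label{eq:exc}
\end{eqnarray}
\end{lemma}

\pf With $L=|y-z|+\ell(z)$, the points $y,z$ both lie in $B(0,L)$ or both lie in $B(b,L)$. If $|a-y|\leq L^{4/3}$, then (\ref{eq:bus}) is immediate. Otherwise, let $p$ be the first point at distance $L^{4/3}$ on a minimizing path from $y$ to $a$. Then
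$$
T(a,z)-T(a,y)\leq T(p,z)-T(p,y)\leq\mu(|p-z|-|p-y|)+CL^{2/3}.
$$
By Lemma \ref{lem:newman}, the directions from $y$ to $p$ and to $a$ differ by at most $CL^{-1/3}$. So replacing $p$ by $a$ on the right costs at most $CL^{2/3}$. The reverse inequality is proved in the same way. For (\ref{eq:exc}), apply (\ref{eq:bus}) with $a=0$ and with $a=v$, letting $y$ be whichever of $0$ and $v$ is closer to $z$. \epf

Call $(z,r)$ \emph{admissible} if
$$
|z|\geq10x,\qquad1\leq r\leq\ell(z)^{1/2},\qquad g_b(z)\geq-5r,\qquad g_{b'}(z)\geq-5r.
$$
Let $\mathcal{A}_0(z,r)$ be the family of discs, including points, with center in $B(z,r)$ and radius at most $r$. Let $\mathcal{A}_1(z,r)$ consist of those with $m>0$. The last two conditions for admissibility hold if some $A\in\mathcal{A}_0(z,r)$ has $g_b(A),g_{b'}(A)\geq-r$.

If $(z,r)$ is admissible, then by (\ref{eq:exc}) the point $z$ is within $C\ell(z)^{5/6}$ of both $[0,b]$ and $[0,b']$. This forces $|z-b|\geq10x$. Hence $0,b,b'$ are all at least $\ell(z)/2$ away from $z$, and the vectors $z$, $b-z$ and $b'-z$ make angles at most $C\ell(z)^{-1/6}$ with $e_1$. In particular,
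\begin{equation}\label{eq:vert}
(z^t-z^{t'})\cdot e_2\geq(t-t')/2\quad\textrm{for }-r\leq t'\leq t\leq r.
\end{equation}
With $d_0$ and $d_1$ evaluated at $\Lambda_N(z)$, define
\begin{eqnarray*}
\theta_0(z,r)&=&\ell(z)^{-1/6}+\sum_{r\leq N\leq\ell(z)}\sqrt{d_0/N},\\
\theta_1(z,r)&=&\ell(z)^{-1/6}+\sum_{r\leq N\leq\ell(z)}\sqrt{\min\{d_0,\,d_1+2r\}/N}.
\end{eqnarray*}
The case $i=1$ of the next lemma says that a single large disc at each scale cannot bend a geodesic.

\begin{lemma}\label{lem:cone}
There is an absolute constant $K\geq1000$ with the following property. Let $(z,r)$ be admissible, $i\in\{0,1\}$ and $\theta_i(z,r)\leq\theta\leq K^{-2}$. For each $A\in\mathcal{A}_i(z,r)$ and $v\in\{b,b'\}$, there is a geodesic from $A$ to $v$ whose trace lies in the cone
\begin{equation}\label{eq:cone}
z_A+\{u;\ |u_2|\leq K\theta(u_1+r)/100\}
\end{equation}
and avoids the ray in direction $e_1$ from the other target.
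\end{lemma}

\pf If $i=0$, take any geodesic from $A$ to $v$, and call its trace the forward part. If $i=1$, take a geodesic from $0$ to $v$ in $\omega+A$. It contains $A$, so its trace consists of a forward and a backward part, both of which we follow away from $z_A$. Write $\ell=\ell(z)$.

\emph{Far from $z$.} Let $y$ be on the forward part, with $|y-z|\geq\ell/20$. By (\ref{eq:split}) and (\ref{eq:bus}),
$$
|z-v|-|y-v|\geq|y-z|-C|y-z|^{2/3}.
$$
The left side is at most the component of $y-z$ in the direction of $v-z$. So $y-z$ makes an angle at most $C\ell^{-1/6}$ with $e_1$. The same holds for the backward part, with $-e_1$. Since $T(A,\cdot)$ is nondecreasing along the forward part, (\ref{eq:bus}) also shows that it does not return to $B(z,\ell/20)$ after reaching distance $\ell/8$ from $z_A$.

Suppose that the forward part meets the ray from the other target at $y$. Let $a$ be an earlier point on it, just outside $A$. Then $T(a,v)-T(a,y)=T(y,v)$ and $|v-y|\geq x/2$. As above, (\ref{eq:bus}) implies that $v-y$ makes a small angle with $v-a$, and hence with $e_1$. This is impossible, since $(v-y)\cdot e_1\leq1$.

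\emph{Near $z$.} Take $z_A$ as origin. For $r\leq N\leq\ell/4$, let $y_+(N)$ and $y_-(N)$ be the first points of norm $N$ on the forward and backward parts. Let $\alpha_N$ be the larger of the angles that $y_+(N)$ and $-y_-(N)$ make with $e_1$, ignoring $y_-$ if $i=0$. Let $\mathcal{C}_N$ be the cone of half-angle $\alpha_N$ around $e_1$. For the largest $N$ we have seen that $\alpha_N\leq C\ell^{-1/6}$. We go down in $N$, assuming inductively that $\alpha_N$ is small.

Let $\Lambda=\Lambda_N(z)$, and let $d$ be the numerator in the corresponding term of $\theta_i$. Deleting at most one disc from $\omega_\Lambda+A$ gives a configuration $\eta$ with defect at most $d$. If $i=0$, the deleted disc is $A$. Put $h=\sqrt{Nd}\leq\theta N$. We apply Lemma \ref{lem:ellipse} with $\omega'=\omega+A$.

Suppose first that the center of the deleted disc is not a vertex strictly between $0$ and $y_+(N)$. Then the forward part up to $y_+(N)$ is within $Ch$ of $[0,y_+(N)]$. Suppose next that it is such a vertex $q$. Then this stretch is within $Ch$ of $[0,q]\cup[q,y_+(N)]$. In this case $i=1$ and $A\in\eta$, so the lemma also applies to the stretch from $y_-(N)$ to $q$, and gives
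$$
N+|q|\leq|q-y_-(N)|+Cd.
$$
It follows that $q$ is within $Ch$ of the ray through $-y_-(N)$, which lies in $\mathcal{C}_N$. In both cases the forward part up to $y_+(N)$ is within $Ch$ of the convex cone $\mathcal{C}_N$. The backward part is treated symmetrically. Hence $\alpha_{N/2}\leq\alpha_N+C\sqrt{d/N}$, and all the angles are at most $C\theta$.

It remains to exclude returns towards $0$. By Lemma \ref{lem:ellipse}, the stretch from $y_+(N/2)$ to $y_+(N)$ is within $Ch$ of the convex hull of its endpoints, together with $q$ if $q$ lies on it. In the latter case $|q|\geq N/2-Ch$, since $y_+(N/2)$ is within $Ch$ of $[0,q]$. So this stretch satisfies $u_1\geq N/4$ and $|u_2|\leq C\theta N$. For the smallest $N$, the whole stretch up to $y_+(N)$ satisfies $u_1\geq-C\theta r$ and $|u_2|\leq C\theta r$. This proves (\ref{eq:cone}) if $K$ is large enough. \epf

We can now use the familiar path crossing argument.

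\begin{lemma}\label{lem:order}
In the setting of Lemma \ref{lem:cone}, let $A,A'\in\mathcal{A}_i(z,r)$ satisfy $(z_{A'}-z_A)\cdot e_2\geq K\theta r/5$. Then $\Delta(A)\leq\Delta(A')$.
\end{lemma}

\pf Take the traces from $A$ to $b'$ and from $A'$ to $b$ given by Lemma \ref{lem:cone}. Extend each by a horizontal ray to the left from its start and to the right from its end. The extended curves change their vertical order, so they meet. In the half-plane $\{y;\ y_1\leq z_1+3r\}$, which contains both discs and both left rays, they are disjoint by (\ref{eq:cone}). Neither curve meets the right ray of the other. So the traces meet at a point outside $A\cup A'$. By (\ref{eq:split}) and the triangle inequality, $T(A,b)+T(A',b')\leq T(A,b')+T(A',b)$. \epf

The lemma gives monotonicity of $\Delta$ only over distances that are not too short. We therefore fix a window $w=w(r)=\kappa r^{0.99}$, where $\kappa\leq K^{-2}/2$ will be chosen later, and define
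$$
\sigma(z,r)=\frac{\big(\Delta(z^{w},r)-\Delta(z^{-w},r)\big)_+}{2w}.
$$
The next lemma bounds any variation of $\Delta$ among smaller discs by an increase of $\Delta$ along larger ones.

\begin{lemma}\label{lem:plant}
In the setting of Lemma \ref{lem:cone}, suppose that $w(r)\leq\theta r$ and $K^2\theta r\leq s\leq r/2$. Let $A,A'\in\mathcal{A}_i(z,r)$ have centers in $B(z,\theta r)$ and radii at most $r-s$, and suppose that $g_b(A),g_{b'}(A)\geq-\theta r$. Then
$$
|\Delta(A)-\Delta(A')|\leq\int_{-K\theta r}^{K\theta r}\sigma(z^t,r)\,\one\{m(z^t,r)\geq s/10\}\,dt.
$$
\end{lemma}

\pf We may assume that $\Delta(A)\neq\Delta(A')$. We first show that
\begin{equation}\label{eq:gain}
m(z^t,r)\geq s/10\quad\textrm{for }|t|\leq(K+1)\theta r.
\end{equation}
Use coordinates $u=y-z$. The four traces from $A,A'$ to $b,b'$ given by Lemma \ref{lem:cone} cross the strip $r-0.9s\leq u_1\leq r-0.1s$. They do so inside the rectangle $\mathcal{R}$ in which also $|u_2|\leq K\theta r/20$. This rectangle is disjoint from $A\cup A'$ and is contained in all the discs $B(z^t,r)$ in (\ref{eq:gain}).

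No disc of $\omega$ contains a disc of radius $s/20$ centered in $\mathcal{R}$. Indeed, it would contain a vertical section of $\mathcal{R}$, so all four traces would meet it there, and (\ref{eq:split}) would give $\Delta(A)=\Delta(A')$.

Take a stretch of the trace from $A$ to $v$ that crosses $\mathcal{R}$ from left to right, from $p$ to $q$. Let $\Lambda=\Lambda_N(z)$ with $r\leq N<2r$, and let $\eta$ attain $d_1(\Lambda)\leq\theta^2N\leq s/100$. Then $T^\eta(p,q)\geq0.39s$. Apart from its gaps, the stretch is covered by discs of $\eta$ and at most three other discs of the geodesic. These are the disc preceding $p$, the disc following $q$, and the deleted disc if its center is a vertex of the stretch. By the previous paragraph they account for lengths at most $s/20$, $s/20$ and $s/10$. So the gaps in the stretch have length at least $0.19s$, and $T(q,v)\leq T(A,v)-0.19s$. Since $B(z^t,r)$ contains both $q$ and $A$, we get $g_v(B(z^t,r))\geq g_v(A)+0.19s$. This proves (\ref{eq:gain}).

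In particular, these discs belong to $\mathcal{A}_i(z,r)$. By (\ref{eq:vert}) and Lemma \ref{lem:order}, both $\Delta(A)$ and $\Delta(A')$ lie in $[\Delta(z^{-t},r),\Delta(z^t,r)]$ whenever $|t-K\theta r|\leq w$. The integral of $\sigma$ in the statement is at least the average of $\Delta(z^t,r)-\Delta(z^{-t},r)$ over these $t$. \epf

\section{A lower bound for the increments}

The goal of this section is to show that $\E[Y_\varphi^2]$ grows at a rate close to $n$. We compare its derivative with the expectation of
$$
\Pi=\int\psi\,d\nu,\quad\textrm{where}\quad\psi(z,r)=\big(m(z,r)-2w(r)\big)_+\,\sigma(z,r).
$$
The constants are chosen in the following order: $\kappa$ small, then a large power of two $M$, then $\delta$ small, then $\lambda$ small, and finally $x$ large. We write $\theta_*=K^{-2}/2$.

A large disc hides whatever lies inside it. The next lemma uses this to extract the probability of a local event.

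\begin{lemma}\label{lem:resample}
Fix $N$ and $R\geq MN$. For each dyadic square $\Lambda$ of side $N$, let $\mathcal{E}_\Lambda$ be an event determined by $\omega_\Lambda$, of probability at most $p$. Let $U(z)\geq0$ be random variables. Suppose that whenever $U(z)>0$, the following hold with $\Lambda=\Lambda_N(z)$: the event $\mathcal{E}_\Lambda$ occurs, all radii in $\omega_\Lambda$ are at most $100N$, and
$$
U(z)\leq\int_{-r/2}^{r/2}\sigma(z^t,r)\,\one\{m(z^t,r)\geq r/20\}\,dt\quad\textrm{for all }r\in[R,2R].
$$
Then
$$
\lambda\int\E[U(z)]\,|z|\,dz\leq CpR^{-1}\exp(\log^\beta2R)\,\E[\Pi].
$$
\end{lemma}

\pf Fix $z$, $r$ and $|t|\leq r/2$, and replace $\omega_\Lambda$ by an independent copy. With probability at least $1/2$, the new radii are also at most $100N$. If $U(z)>0$, all old and new discs then lie in $B(z,r/100)$. This set is contained in both discs that define $\sigma(z^t,r)$, so $\sigma(z^t,r)$ is unchanged. Also, $m(z^t,r)$ changes by at most $r/50$. If it was at least $r/20$, the new value of $\psi(z^t,r)$ is therefore at least $r\sigma(z^t,r)/50$. The new configuration is independent of $\mathcal{E}_\Lambda$, so
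$$
\E[U(z)]\leq\frac{100p}{r}\int_{-r/2}^{r/2}\E[\psi(z^t,r)]\,dt.
$$
Integrate against $\lambda|z|\,dz$, which is preserved by $z\mapsto z^t$. Then average over $r\in[R,2R]$ and use (\ref{eq:f}). \epf

\begin{prop}\label{prop:sign}
If $\lambda$ is small enough and $x$ is large, then
$$
\frac{d}{d\varphi}\E[Y_\varphi^2]\geq\E[\Pi]-n/x.
$$
\end{prop}

\pf By Proposition \ref{prop:id}, the left side equals $2\E\int m\,\partial\Delta\,d\nu$.

\emph{Step 1: Smoothing.} If $m(z,r)>0$, let
$$
\osc(z,r)=\sup\{|\Delta(z^t,r)-\Delta(z,r)|;\ |t|\leq2w,\ m(z^t,r)>0\},
$$
and let $\osc(z,r)=0$ otherwise. Note that $\osc\leq4w$. Fix $r$ and a circle around the origin. Put $m_1=(m-2w)_+$, and let $\bar m_1(z)$ be the average of $m_1(z^t)$ over $|t|\leq w$. Then
\begin{equation}\label{eq:smooth}
\oint\bar m_1\,\partial\Delta=\oint m_1\,\frac{\Delta(z^w,r)-\Delta(z^{-w},r)}{2w}.
\end{equation}
The remainder $m_2=m-\bar m_1$ is 4-Lipschitz and satisfies $0\leq m_2\leq\min(m,4w)$. Take a partition of unity $(\zeta_j)$ on the circle, with bounded overlap, supports of length at most $2w$ and $|\partial\zeta_j|\leq C/w$. If $\zeta_jm_2$ is not identically zero, let $\Delta_j$ be the value of $\Delta$ at a point where it is positive. Then $\oint\zeta_jm_2\,\partial\Delta=-\oint(\Delta-\Delta_j)\,\partial(\zeta_jm_2)$, and summing gives $|\oint m_2\,\partial\Delta|\leq C\oint\osc$.

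Call $(z,r)$ \emph{good} if
$$
|z|\geq10x,\qquad r\leq\ell(z)^{1/10},\qquad\theta_1(z,r)\leq w(r)/(Kr),
$$
and \emph{bad} otherwise. If $m_1(z,r)>0$, then $m(z^{\pm w},r)>0$. So, on $\Omega$, the integrand on the right of (\ref{eq:smooth}) equals $\psi$ at good pairs, by Lemma \ref{lem:order}. At bad pairs it is at least $\psi-2(r/w)\,\osc$. Thus, on $\Omega$,
\begin{equation}\label{eq:decomp}
\int m\,\partial\Delta\,d\nu\geq\Pi-C\int_{\rm good}\osc\,d\nu-C\int_{\rm bad}\frac rw\,\osc\,d\nu.
\end{equation}
Since $\bar m_1\leq m$, we also always have $\Pi\leq\int m|\partial\Delta|\,d\nu$. In particular $\E[\Pi]<\infty$.

\emph{Step 2: The complement of $\Omega$.} W.o.p.\ in $L$, geodesics between lattice points of a given disc of radius $L$ use only discs of radius at most $L^{0.1}$. Together with Proposition \ref{prop:upper}, this shows that w.o.p.\ in $x$ the event $\Omega$ holds even after any one disc is deleted. Let $\Phi$ be the indicator that this fails. For $t\geq x^{30}$ we have $n^2\leq\exp(\frac13\log^\beta t)$, so a union bound over the discs centered in $B(0,3n)$ and Lemma \ref{lem:linear} give $\|Z_\varphi\|_2=O(nx^{30})$. By Lemma \ref{lem:one},
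\begin{equation}\label{eq:offOmega}
\E\Big[\one_{\Omega^c}\int m|\partial\Delta|\,d\nu\Big]\leq4\E[\Phi Z_\varphi]=o(n/x).
\end{equation}

\emph{Step 3: Good pairs.} Let $(z,r)$ be good, with $m(z,r)>0$. Put $s=r^{0.99}$ and $r'=r+s$. Then $\theta_1(z,r')\leq2\theta_1(z,r)$. On $\Omega$, Lemma \ref{lem:plant} applies at $(z,r')$ with $i=1$ and $\theta=2w(r)/r'$, and gives
$$
\osc(z,r)\leq\frac{20}{s}\int_{-2Kw(r)}^{2Kw(r)}\psi(z^t,r')\,dt.
$$
By (\ref{eq:f}), $f(r)dr\leq Cf(r')dr'$. Hence $\int_{\rm good}\osc\,d\nu\leq CK\kappa\,\Pi$. We fix $\kappa$ so small that the good pairs subtract at most $\Pi/4$ in (\ref{eq:decomp}).

\emph{Step 4: Bad pairs.} For a square $\Lambda$ of side $N$, let $\mathcal{E}_\Lambda(r)$ be the event that
$$
\min\{d_0(\Lambda),\,d_1(\Lambda)+2r\}>\delta N^{0.98},
$$
and let $p_N(r)$ be its probability. On this event, either $d_1>\delta N^{0.98}/2$, or both $r>\delta N^{0.98}/4$ and $d_0>\delta N^{0.98}$. Also, $\omega_\Lambda$ is nonempty. By Lemma \ref{lem:defect},
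\begin{equation}\label{eq:two}
\int p_N(r)f(r)\,dr\leq C_\delta\min\{\lambda N^2,\ \exp(-\tfrac32\log^\beta N)\}.
\end{equation}
We discard the pairs with $|z|<10x$, those with $r>\ell(z)^{1/10}$, and those for which $\mathcal{E}_{\Lambda_N(z)}(r)$ occurs for some $N>\ell(z)^{1/5}$. Since $(r/w)\,\osc\leq4r$, their expected contribution is
$$
O(x^3)+O\Big(\int\ell(z)^{-10}|z|\,dz\Big)=o(n/x).
$$
For any other bad pair, $\mathcal{E}_{\Lambda_N(z)}(r)$ occurs for some $N\in[r,\ell(z)^{1/5}]$. Indeed, if it did not, then $\theta_1(z,r)\leq\ell(z)^{-1/6}+C\sqrt\delta\,r^{-0.01}$ and the pair would be good. Let $N$ be the largest such scale. Then
\begin{equation}\label{eq:above}
d_1(\Lambda_{N'}(z))\leq\delta N'^{\,0.98}\quad\textrm{for all }N'>N.
\end{equation}
We may assume that $m(z,r)>0$, so that no disc of $\omega$ contains $B(z,r)$. In particular, all radii in $\omega_{\Lambda_N(z)}$ are at most $100N$.

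Call $R$ \emph{clean} if no disc of radius above $R/M$ is centered in $B(z,60MR)$. At least one of $MN$ and $M^4N$ is clean. Otherwise there is a disc of radius above $N$ centered in $B(z,60M^2N)$, and a disc of radius above $M^3N$ centered in $B(z,60M^5N)$. The first does not contain $B(z,r)$, so its radius is at most $61M^2N$ and the two are distinct. By (\ref{eq:rad}), we then have $d_1\geq N/2$ at the scale $N'=64M^5N$. This contradicts (\ref{eq:above}) for small $\delta$.

Let $R\in\{MN,M^4N\}$ be clean, and let $r'\in[R,2R]$. At scales $N'\leq MR$ we have $d_0\leq d_1+2R/M$, and at larger scales we use $d_1+2r'\leq d_1+4R$. With (\ref{eq:above}), this gives
$$
\theta_1(z,r')\leq\ell(z)^{-1/6}+C\sqrt\delta+C/\sqrt M\leq\theta_*.
$$
On $\Omega$, Lemma \ref{lem:plant} therefore applies at $(z,r')$, with $i=1$, $\theta=\theta_*$ and $s=r'/2$, to the discs that define $\osc(z,r)$.

Now fix $r$, $N$ and $R$. Let $U(z)=\osc(z,r)$ when $\Omega$ occurs and $(z,r)$ is a pair as above with these values of $N$ and $R$, and let $U(z)=0$ otherwise. We have verified the hypotheses of Lemma \ref{lem:resample}, with $p=p_N(r)$. Since $r/w\leq N/\kappa$, that lemma and (\ref{eq:two}) yield
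$$
\E\Big[\one_\Omega\int_{\rm bad}\frac rw\,\osc\,d\nu\Big]\leq o(n/x)+\frac{C_\delta}{\kappa}\,\E[\Pi]\sum_Ne^{\log^\beta(2M^4N)}\min\{\lambda N^2,\,e^{-\frac32\log^\beta N}\}.
$$
By dominated convergence, the sum tends to zero with $\lambda$. So for small $\lambda$ the bad pairs subtract at most $\E[\Pi]/4+o(n/x)$ in expectation. Together with (\ref{eq:decomp}), (\ref{eq:offOmega}) and Step 3, this gives $\E\int m\,\partial\Delta\,d\nu\geq\E[\Pi]/2-o(n/x)$. \epf

From now on $\lambda$ is fixed. To bound $\E[\Pi]$ from below, we need to know that the routes to $b$ and $b'$ are close to each other. Let $\Gamma_v=\{y;\ g_v(y)=0\}$ be the set of points on minimizing paths from $0$ to $v$. Let $J$ be the set of $\varrho\in[0.6n,0.8n]$ such that the circle of radius $\varrho$ around the origin contains points $y\in\Gamma_b$ and $y'\in\Gamma_{b'}$ with $|y-y'|\leq x^2$.

\begin{lemma}\label{lem:close}
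With probability $1-o(1)$, the set $J$ has measure at least $n/10$.
\end{lemma}

\pf Fix $\varrho$ and consider the targets $v_j=b_{j\varphi}$, $0\leq j\leq1/\varphi$. Call $j$ regular if the event $\Omega$, rotated by $j\varphi$, occurs. By (\ref{eq:exc}), each $y\in\Gamma_{v_j}$ is then within $C(x+|y-v_j|)^{5/6}$ of $[0,v_j]$. So $\Gamma_{v_j}$ avoids the outward radial ray from every other target, and outside the circle it has arguments in $[-1,2]$.

For regular $j$, let $\vartheta_j$ be the infimum, over minimizing paths to $v_j$, of the argument of the last point on the circle. If $j<j'$ are regular, then $\vartheta_j\leq\vartheta_{j'}$. Otherwise some minimizing path to $v_{j'}$ would leave the circle at an argument below $\vartheta_j$. It would then cross a minimizing path to $v_j$ outside the circle, and switching paths there would contradict the definition of $\vartheta_j$.

Hence the differences $\vartheta_{j+1}-\vartheta_j$ over consecutive regular indices sum to at most 3, and at most $3n/x^2$ of them exceed $x^2/n$. There are at least $n/(3x)$ pairs of consecutive indices. By rotation invariance, $P(\varrho\notin J)\leq9/x+2P(\Omega^c)$. Now integrate over $\varrho$ and use Markov's inequality. \epf

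\begin{prop}\label{prop:mass}
$\E[\Pi]\geq nx^{-o(1)}$.
\end{prop}

\pf Call a dyadic square $\Lambda$ of side $N$ \emph{rough} if $d_0(\Lambda)>\delta N/(1+\log N)^3$, and \emph{free} if no larger dyadic square containing it is rough. Let $q_N$ be the probability of being rough. Since $\beta<2$, Lemma \ref{lem:defect} gives
\begin{equation}\label{eq:rough}
q_NN^{-3}\exp(\log^\beta2MN)\leq\exp\big(O(\log^{\beta-1}N\,\log\log N)\big)=N^{o(1)}.
\end{equation}
By a union bound, with probability $1-o(1)$ every rough square has $N\leq\ell(z_\Lambda)^{1/5}$, and every rough square with $|z_\Lambda|\leq2n$ has $N\leq x^{30}$. Let $\Omega'$ be the event that this holds together with $\Omega$ and the conclusion of Lemma \ref{lem:close}.

Suppose that $\Omega$ occurs and that $\Lambda$ is free, with $|z_\Lambda|\geq n/4$ and $N\leq\ell(z_\Lambda)^{1/5}$. Then let $U(\Lambda)$ be the oscillation of $\Delta$ over the points $y\in B(z_\Lambda,2N)$ with $g_b(y),g_{b'}(y)\geq-4N$. In all other cases, or if there are no such points, let $U(\Lambda)=0$.

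For such a square, (\ref{eq:rad}) at scale $64N$ shows that all radii in $\omega_\Lambda$ are at most $100N$. Also, $\theta_0(z,r)\leq\ell(z)^{-1/6}+C\sqrt\delta\leq\theta_*$ for $z\in\Lambda$ and $r\in[MN,2MN]$. Hence Lemma \ref{lem:plant} applies with $i=0$, $\theta=\theta_*$ and $s=r/2$, and Lemma \ref{lem:resample} applies with $R=MN$. We take $\mathcal{E}_\Lambda$ to be either the sure event or the event that $\Lambda$ is rough. Summing over the squares of side $N$, we obtain
\begin{equation}\label{eq:sums}
\E\sum_\Lambda U(\Lambda)\leq a_N\frac{\E[\Pi]}{n},\qquad\E\sum_{\Lambda\ \rm rough}U(\Lambda)\leq q_Na_N\frac{\E[\Pi]}{n},
\end{equation}
where $a_N=O(N^{-3}\exp(\log^\beta2MN))$.

Let $\Sigma_1$ be the sum of $U(\Lambda)$ over all unit squares and all rough squares of side at most $x^{30}$. Let $\Sigma_2$ be the sum over all squares of side $N_x$, where $x^2\leq N_x<2x^2$. We claim that on $\Omega'$,
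\begin{equation}\label{eq:either}
\Sigma_1\geq1\quad\textrm{or}\quad\Sigma_2\geq n/(30x^2).
\end{equation}
Note that $\Delta=g_{b'}\leq0$ on $\Gamma_b$, and that $\Delta\geq0$ on $\Gamma_{b'}$.

Suppose first that some $y\in\Gamma_b$ with $|y|\geq n/2$ has $\Delta(y)\geq-1$. A minimizing path from $y$ to $b$ lies in $\Gamma_b$ and stays outside $B(0,n/3)$. By (\ref{eq:exc}), $\Delta(b)<-2$, so $\Delta$ takes every value in $[-2,-1]$ on this path. Each point where it does so lies in a maximal rough square or in a free unit square. Hence $\Sigma_1\geq1$.

Suppose next that there is no such $y$. For $\varrho\in J$, the points $y,y'$ in the definition of $J$ then satisfy $\Delta(y')-\Delta(y)\geq1$, and both $g_b$ and $g_{b'}$ are at least $-2x^2$ at these points. If one of these points $y$ lies in a rough square of side above $N_x$, the maximal such square has $U\geq1$, and $\Sigma_1\geq1$. If not, each of them lies in a free square of side $N_x$ with $U\geq1$. There are at least $n/(30x^2)$ of these squares. This proves (\ref{eq:either}).

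By (\ref{eq:rough}), (\ref{eq:sums}) and Markov's inequality,
$$
1-o(1)\leq\Big(x^{o(1)}+\frac{30x^2a_{N_x}}{n}\Big)\frac{\E[\Pi]}{n}.
$$
The second term in the parenthesis tends to zero, since $\log n=5\log^\beta x$ and $2^\beta<4$. \epf

Integrating Propositions \ref{prop:sign} and \ref{prop:mass} over $\varphi\in[x/n,2x/n]$, we arrive at the counterpart of (\ref{eq:holder}):
\begin{equation}\label{eq:lower}
\E[Y_{2x/n}^2]\geq x^{1-o(1)}\quad\textrm{when }n=\exp(5\log^\beta x).
\end{equation}

\section{Proof of the main theorems}

\emph{Proof of Theorem \ref{th:main}:} The upper bounds follow from Proposition \ref{prop:upper}, with Lemma \ref{lem:linear} controlling the tail of $D_n$.

For the lower bound on the variance, fix a small $\varepsilon>0$. Let $L$ be large and write $V_L=\Var\,T(0,Le_1)$. Take $x=L^{2/3-4\varepsilon}$, $n=\exp(5\log^\beta x)$ and $\varphi=2x/n$. For $v\in\{b,b'\}$, let $y_v$ be the first point at distance $L$ from $v$ on a minimizing path from $v$ to $0$. By the triangle inequality,
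$$
|Y|\leq\max_v|T(y_v,b)-T(y_v,b')|.
$$
By Proposition \ref{prop:upper} and Lemma \ref{lem:newman}, w.o.p.\ in $L$ both vectors $v-y_v$ make angles at most $L^{-1/3+\varepsilon}$ with $e_1$. Since $b'-b$ is vertical up to an angle $\varphi$, the distances from $y_v$ to $b$ and to $b'$ then differ by at most $CxL^{-1/3+\varepsilon}=CL^{1/3-3\varepsilon}$. So there are deterministic arcs $I_b$ and $I_{b'}$, of length $CL^{2/3+\varepsilon}$, on the circles of radius $L$ around $b$ and $b'$, such that each $y_v$ is within $CL^{1/3-3\varepsilon}$ of both arcs. Therefore, w.o.p.,
$$
|Y|\leq\sum_v\ \sup_{y\in I_v}\big|T(v,y)-\E[T(0,Le_1)]\big|+CL^{1/3-3\varepsilon}.
$$
Place $O(L^{9\varepsilon})$ mesh points on each arc, with spacing $L^{2/3-8\varepsilon}$. By (\ref{eq:holder}) at distance $L$, and a union bound over points with unit spacing, w.o.p.\ $T(v,\cdot)$ varies by at most $L^{1/3-3\varepsilon}$ between neighboring mesh points. At each mesh point it has variance $V_L$. Since $|Y|\leq2x$ always, (\ref{eq:lower}) gives
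$$
L^{2/3-4\varepsilon-o(1)}\leq\E[Y^2]\leq O(L^{9\varepsilon})V_L+O(L^{2/3-6\varepsilon}).
$$
Hence $V_L\geq L^{2/3-14\varepsilon}$ for all large $L$.

It remains to bound $\E[D_n]$ from below, for all large $n$. The argument for (\ref{eq:copies}) is valid with $W=4n$ and $\varphi=\pi/2$. Together with (\ref{eq:deriv}), it gives
$$
V_n\leq C\int_0^{\pi/2}\E[Z_\varphi]\,d\varphi+O(1).
$$
The center of a pivotal disc is within $D_n$ of $[0,b]$ and within $D_n'$ of $[0,b_\varphi]$, where $D_n'$ has the same distribution as $D_n$. It is therefore within $C(D_n+D_n')/\varphi$ of the origin. Its radius is at most $n^\varepsilon$ w.o.p. So
$$
\E[Z_\varphi]=O\big(n^\varepsilon\min\{n,\ \E[D_n]/\varphi\}+1\big),
$$
and $V_n=O(n^{2\varepsilon}(1+\E[D_n]))$. The lower bound on $V_n$ completes the proof. \epf

\emph{Proof of Theorem \ref{th:shape}:} By Proposition \ref{prop:upper} on dyadic scales, w.o.p.\ in $t$,
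$$
\big|T(0,y)-\mu|y|\big|\leq(t+|y|)^{1/3+\varepsilon/2}\quad\textrm{for all }y\in\mathbb{R}^2.
$$
On this event $H_s\leq s^{1/3+\varepsilon}$ for all $s\geq t$, provided that $t$ is large. This proves the almost sure statement. With Lemma \ref{lem:linear} for the tail of $H_t$, it also gives $\E[H_t]\leq t^{1/3+o(1)}$.

For the converse, let $n=t/\mu$. Since $T(0,\cdot)$ is 1-Lipschitz, the definition of $H_t$ implies that $|T(0,ne_1)-t|\leq H_t$. The left side is at most $n$, and w.o.p.\ at most $n^{1/3+\varepsilon}$. Hence
$$
V_n\leq\E\big[(T(0,ne_1)-t)^2\big]\leq n^{1/3+\varepsilon}\,\E[H_t]+O(1),
$$
and Theorem \ref{th:main} gives $\E[H_t]\geq t^{1/3-o(1)}$. \epf

\section*{References}

Armstrong, S. and Bou-Rabee, A. (2026): Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.

Baik, J., Deift, P. and Johansson, K. (1999): On the distribution of the length of the longest increasing subsequence of random permutations, \emph{J. Amer. Math. Soc.} \textbf{12}, 1119-1178.

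Bal\'azs, M., Cator, E. and Sepp\"al\"ainen, T. (2006): Cube root fluctuations for the corner growth model associated to the exclusion process, \emph{Electron. J. Prob.} \textbf{11}, 1094-1132.

Basu, R., Sidoravicius, V. and Sly, A. (2023): Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143.

Basu, R., Sidoravicius, V. and Sly, A. (2026): Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.

Benjamini, I., Kalai, G. and Schramm, O. (2003): First passage percolation has sublinear distance variance, \emph{Ann. Prob.} \textbf{31}, 1970-1978.

Cator, E. and Groeneboom, P. (2006): Second class particles and cube root asymptotics for Hammersley's process, \emph{Ann. Prob.} \textbf{34}, 1273-1295.

Chatterjee, S. (2013): The universal relation between scaling exponents in first-passage percolation, \emph{Ann. Math.} \textbf{177}, 663-697.

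Deijfen, M. (2003): Asymptotic shape in a continuum growth model, \emph{Adv. Appl. Prob.} \textbf{35}, 303-318; arXiv:1509.06946.

Gou\'er\'e, J.-B. and Marchand, R. (2008): Continuous first-passage percolation and continuous greedy paths model: linear growth, \emph{Ann. Appl. Prob.} \textbf{18}, 2300-2319.

Gou\'er\'e, J.-B. and Th\'eret, M. (2017): Positivity of the time constant in a continuous model of first passage percolation, \emph{Electron. J. Prob.} \textbf{22}, paper 49.

Gu, Y. and Quastel, J. (2024): Integration by parts and invariant measure for KPZ, arXiv preprint.

Gu, Y., Quastel, J. and Xian, T. (2026): Height function covariance and point-to-line coalescence in the directed landscape, arXiv:2611.33444.

Howard, C.D. and Newman, C.M. (2001): Geodesics and spanning trees for Euclidean first-passage percolation, \emph{Ann. Prob.} \textbf{29}, 577-623.

Johansson, K. (2000): Transversal fluctuations for increasing subsequences on the plane, \emph{Prob. Th. Rel. Fields} \textbf{116}, 445-456.

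Kardar, M., Parisi, G. and Zhang, Y.-C. (1986): Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} \textbf{56}, 889-892.

Kesten, H. (1993): On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Prob.} \textbf{3}, 296-338.

Last, G. and Penrose, M. (2018): \emph{Lectures on the Poisson Process}, Cambridge University Press.

Newman, C.M. (1995): A surface view of first-passage percolation, \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, 1017-1023, Birkh\"auser.

Newman, C.M. and Piza, M.S.T. (1995): Divergence of shape fluctuations in two dimensions, \emph{Ann. Prob.} \textbf{23}, 977-1005.

Richardson, D. (1973): Random growth in a tessellation, \emph{Proc. Cambridge Phil. Soc.} \textbf{74}, 515-528.

Talagrand, M. (1995): Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. IH\'ES} \textbf{81}, 73-205.

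\end{document}
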